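\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ft}{\mathfrak t}
\newcommand{\hW}{\widehat W}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\rmod}{\operatorname{mod}}

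\title[Representification of Coulomb branches]{Representification of Coulomb branches, and of instanton moduli spaces in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Frenkel, Penkov and Serganova asked for realizations of the geometric categorifications of Fock space as categories of representations. We give such a realization, by an explicit associative algebra $\Lambda$, for the Coulomb branch of an arbitrary reductive group and representation. Each Braverman--Finkelberg--Nakajima partial resolution, smooth or not, carries a Cohen--Macaulay sheaf of algebras which is derived equivalent to $\Lambda$. On a smooth resolution this sheaf is the endomorphism sheaf of a tilting bundle. For quiver gauge theories the ground field is arbitrary. In particular, we obtain tilting bundles in every characteristic on the moduli spaces of framed sheaves of any rank on the plane, and on the Springer resolution of type $A$. The proof uses a degeneration to toric modules in place of quantization in large characteristic.
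\end{abstract}

\maketitle

\section{Introduction}

Let $\fM(r,v)$ be the moduli space of framed torsion free sheaves of rank $r$ and second Chern class $v$ on the projective plane. The Euler characteristics of these spaces satisfy
\begin{equation}\label{euler}
\sum_{v\geq 0}\chi(\fM(r,v))\,q^v=\prod_{i\geq 1}(1-q^i)^{-r}.
\end{equation}
The right-hand side of (\ref{euler}) is the character of the Fock space of $r$ bosons. Replacing Euler characteristics by cohomology leads to a geometric form of the boson-fermion correspondence \cite{LS}. The next step is to replace cohomology by derived categories of coherent sheaves. In rank one, for Hilbert schemes of points on ALE spaces, this was done by Cautis and Licata \cite{CL}. Frenkel, Penkov and Serganova \cite{FPS} categorified the Fock space by tensor modules over $sl(\infty)$. They asked whether the geometric categories are also categories of representations, and called such a realization a \emph{representification}.

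In rank one and over $\CC$ an answer can be assembled from known results. Let $B=\CC[x,y]\rtimes\Gamma$ for a finite group $\Gamma\subset SL(2,\CC)$. By \cite{KV}, \cite{BKR} and \cite{H}, the Hilbert scheme of $v$ points on the corresponding ALE space is derived equivalent to $B^{\otimes v}\rtimes S_v$. Schur--Weyl duality turns modules over this algebra into polynomial modules over $gl(\infty)\otimes B$. This argument does not extend to $r>1$, since $\fM(r,v)$ is in general not a resolution of a finite quotient singularity. It also fails in characteristic $p\leq v$, where $B^{\otimes v}\rtimes S_v$ has infinite global dimension.

In this paper we give a construction which is free of both restrictions. Its natural generality is that of Coulomb branches. To a reductive group $G$ and a representation $N$, Braverman, Finkelberg and Nakajima attach an affine variety $M_0$ and partial resolutions $M_\theta\to M_0$, see \cite{BFN1}, \cite{BFN3}. Over $\CC$ these include the quiver varieties of finite and affine type $A$, the hypertoric varieties, and the slices in affine Grassmannians of type $ADE$. We work over a field $k$ in which the torsion index of $G$ is invertible and in which no root of $G$ and no nonzero weight of $N$ vanishes. For a quiver gauge theory every field has these properties.

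We consider an algebra $\Lambda$ which is built from polynomials and divided differences, has an explicit basis, and does not depend on $\theta$. Our main result, Theorem \ref{main}, provides a Cohen--Macaulay sheaf of algebras $\cA$ on each $M_\theta$ and an equivalence
\begin{equation}\label{intro1}
D^b(\coh(M_\theta,\cA))\simeq D^b(\rmod\Lambda).
\end{equation}
If $M_\theta$ is smooth, then $\cA=\cEnd(\cQ)$ for a tilting bundle $\cQ$, and (\ref{intro1}) becomes
\begin{equation}\label{intro2}
D^b(\coh M_\theta)\simeq D^b(\rmod\Lambda).
\end{equation}

In section 3 we define a category $\BB$ whose objects are the points off a periodic hyperplane arrangement. Its morphism spaces have bases given by minimal galleries. In section 4 we recover both $M_\theta$ and $\Lambda$ from $\BB$. The key observation is made in section 5: the leading terms of the graded module defining $\cA$ are governed by the points of a \emph{translate of a lattice} in a polyhedral cone. Hochster's theorem then yields both the Cohen--Macaulay property of $\cA$ and the vanishing of its higher cohomology. In section 6 we show that $\cA$ is a matrix algebra in codimension one. In section 7 we prove that $\cA$ generates the derived category, by moving a parameter across walls. In section 8 we compare integral models, and conclude that (\ref{intro2}) holds over every field for the spaces $\fM(r,v)$, for their $\ZZ/\ell$-equivariant analogues, and for the cotangent bundle of the flag variety of $GL(v)$.

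Tilting bundles on symplectic resolutions have been constructed by Bezrukavnikov and Kaledin \cite{BK}, \cite{Ka}, and for the Springer resolution by Bezrukavnikov and Mirkovi\'c \cite{BM}. These constructions use quantization in characteristic $p$ and require $p$ to be large. The work closest to ours is that of Webster. The category $\BB$ and its bases are versions of those in \cite{W1}. The equivalence (\ref{intro2}) is proved in \cite{W2}, by the method of Bezrukavnikov and Kaledin, for smooth $M_\theta$ in characteristic zero or in large characteristic. What is new here is the singular case (\ref{intro1}), already over $\CC$, the case of small characteristic, and the method of proof. Our definition of $\BB$ by two integrality conditions follows Teleman's description of Coulomb branches \cite{T}, and the filtration in section 5 extends the one in \cite[Section 6]{BFN1}. The toric modules which occur are the conic modules of \cite{BG}. For tilting bundles when $G$ is a torus, see \cite{SV} and \cite{MW}. Over $\CC$, the Cohen--Macaulay property of $M_0$ itself follows from \cite{Be}.

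Two things are not done here. The algebra $\Lambda$ is associative, and we do not present its modules as modules over a Lie algebra of the kind envisaged in \cite{FPS}. Also, we verify the smoothness of $M_\theta$ in small characteristic only for the families in section 8. It would be interesting to know whether, for a quiver gauge theory, smoothness over $\CC$ always implies smoothness over $\ZZ$.

\section{Recollection of the affine nil Hecke ring}

Let $G$ be a connected complex reductive group of rank $n$. Fix a maximal torus $T$ with cocharacter lattice $X$, roots $\Delta\supset\Delta^+$ and Weyl group $W$. Let $N=\bigoplus_{j\in J}N_j$ be a finite-dimensional representation of $G$, and let the torus $F=(\CC^\times)^J$ scale the summands. Denote the standard characters of $F$ by $m_j$. Let $\Phi$ be the multiset of those weights of $T\times F$ in $N$ which are nontrivial on $T$. Thus each $\varphi\in\Phi$ has the form $\bar\varphi+m_j$, where $\bar\varphi\neq0$ is a character of $T$.

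Let $\ZZ'$ be obtained from $\ZZ$ by inverting the torsion index of $G$ \cite{D}. If $G$ is a product of general linear groups, then $\ZZ'=\ZZ$. Let $S$ be the symmetric algebra over $\ZZ'$ of the character lattice of $T\times F$, and let $K$ be its field of fractions.

We write the elements of $\hW=X\rtimes W$ as $y^\lambda u$. This group acts on $K$ through $W$. It also acts by affine transformations on
$$E=(X\oplus\ZZ^J)\otimes\RR,$$
preserving the component in $\RR^J$. We call this component the {\it level} of a point.

The {\it root hyperplanes} $\{\alpha=i\}$ and the {\it matter hyperplanes} $\{\varphi=i\}$, for $\alpha\in\Delta$, $\varphi\in\Phi$, $i\in\ZZ$, form a locally finite arrangement in $E$. It is stable under $\hW$ and $\ZZ^J$, and no hyperplane is of both kinds. The components of its complement are the {\it chambers}, and their points are called {\it regular}. The components of the complement of the root hyperplanes alone are the {\it alcoves}. We write $x_+=\max(x,0)$, and for regular $z,b$ we set
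$$\delta(z,b)=\prod_{\alpha\in\Delta}\alpha^{(\fl{\alpha(b)}-\fl{\alpha(z)})_+}.$$
This product has one factor for each root hyperplane separating $z$ from $b$.

A pair $(a,b)$ of regular points defines a partial order $\prec$ on $\hW$. It is generated by the relations $rw\prec w$, where $r$ is the reflection in a root hyperplane separating $wa$ from $b$. If $a$ and $b$ lie in one alcove, this is the Bruhat order. In general it is a right translate of the Bruhat order. In particular, only finitely many elements lie below a given one.

The nil Hecke ring $\HH$ is the subring of $K\rtimes\hW$ generated by $S$, $\hW$ and the elements $\alpha^{-1}(1-r)$, where $r$ is the reflection in a hyperplane $\{\alpha=i\}$. We use the following standard facts.

\begin{itemize}
\item[(H1)] For any regular $a,b$, the left $S$-module $\HH$ has a basis of the form
$$\delta(wa,b)^{-1}w+\sum_{u\prec w}f_{u,w}\,u,\qquad w\in\hW,\quad f_{u,w}\in K.$$
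If $a,b$ lie in one alcove, this is, up to signs, the basis of products of divided differences along reduced words \cite{KK}, with the imaginary root set to zero. The general case follows by right multiplication by an element of $\hW$.

\item[(H2)] Let $r_1,\dots,r_l$ be the reflections in the hyperplanes successively crossed by a minimal gallery of alcoves from $z$ to $b$. Then each nonempty subproduct of $r_l\cdots r_1$ is $\prec 1$ for the pair $(z,b)$. This is the subword property of the Bruhat order.

\item[(H3)] Let $\HH_0\subset\HH$ be generated by $S$ and the divided differences of $W$. By \cite{D}, $S$ is free of rank $|W|$ over $S^W$ and $\HH_0=\End_{S^W}(S)$. For a dominant $\mu\in X$ with stabilizer $W_\mu$, the operator
$$\partial_\mu=\sum_{u\in W_\mu}u\circ\prod_{\alpha\in\Delta^+,\ \alpha(\mu)=0}\alpha^{-1}$$
lies in $\HH_0$, and $\partial_\mu(h_\mu)=1$ for some $h_\mu\in S$. In particular, $\mathbf e=\partial_0h_0$ is an idempotent of rank one in $\HH_0$.
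\end{itemize}

For $\zeta\in E$ put $\|\zeta\|=\sum_{\alpha\in\Delta^+}|\alpha(\zeta)|$. This is a $W$-invariant seminorm. The equality $\|\zeta+\zeta'\|=\|\zeta\|+\|\zeta'\|$ holds exactly when $\zeta$ and $\zeta'$ lie in a common closed Weyl chamber.

\begin{lemma}\label{norm}
Let $r$ be the reflection in $\{\alpha=i\}$, and let $z,b\in E$ satisfy $\alpha(b)\leq i\leq\alpha(z)$. Then $\|rz-b\|\leq\|z-b\|$. The inequality is strict if $\alpha(b)<i<\alpha(z)$.
\end{lemma}

\begin{proof}
The point $rz-b=z-b-(\alpha(z)-i)\alpha^\vee$ lies on the segment from $z-b$ to $s_\alpha(z-b)$. The seminorm takes the same value at the two ends, and each of its summands is convex. In the strict case the point is interior to the segment, and there $|\alpha|$ is smaller than at the ends.
\end{proof}

\section{The category $\BB$ and its bases}

For regular $z,b$ set
$$\varepsilon(z,b)=\prod_{\varphi\in\Phi}\varphi^{\fl{\varphi(z)}-\fl{\varphi(b)}},\qquad
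\pi(z,b)=\prod_{\varphi\in\Phi}\varphi^{(\fl{\varphi(b)}-\fl{\varphi(z)})_+},\qquad
c(z,b)=\frac{\pi(z,b)}{\delta(z,b)}.$$
These functions are $\hW$-equivariant, and $\varepsilon(z,b)\varepsilon(b,b')=\varepsilon(z,b')$. For $D=\sum_wD_ww\in K\rtimes\hW$ put $D^{a,b}=\sum_w\varepsilon(wa,b)D_ww$. Then $(D'D)^{a,b'}=(D')^{b,b'}D^{a,b}$. Hence we obtain a category $\BB$ whose objects are the regular points and whose morphisms are
$$\BB(a,b)=\{D\in\HH\mid D^{a,b}\in\HH\}.$$
The space $\BB(a,b)$ depends only on the chambers of $a$ and $b$. It does not change when both points are translated by the same element of $\ZZ^J$. Each $w\in\hW$ is an isomorphism from $a$ to $wa$, and $\pi(a,b)\in\BB(a,b)$.

Suppose that $z$ and $b$ lie in chambers with a common facet. If the facet lies in a matter hyperplane, put $\rho(z,b)=\pi(z,b)$. If it lies in a root hyperplane with reflection $r$, put $\rho(z,b)=\delta(z,b)^{-1}(1-r)$. In the second case $rz$ lies in the chamber of $b$, and $\varepsilon(z,b)=\varepsilon(rz,b)=1$. So $\rho(z,b)\in\BB(z,b)$ in both cases.

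For arbitrary regular $z,b$ choose a gallery of chambers from $z$ to $b$ which crosses no hyperplane twice. Let $\rho(z,b)\in\BB(z,b)$ be the composition of the morphisms attached to its steps. It may depend on the gallery.

\begin{lemma}\label{gallery}
(a) $\rho(z,b)=c(z,b)+\sum_{u\prec1}f_uu$ with $f_u\in K$.

(b) For $w\in\hW$, the element $w\rho(z,b)w^{-1}$ is a possible choice of $\rho(wz,wb)$.

(c) If no hyperplane separates a regular point $p$ from both $z$ and $b$, then $\rho(p,b)\rho(z,p)$ is a possible choice of $\rho(z,b)$.
\end{lemma}

\begin{proof}
For (a), expand the product and apply (H2). For (b), apply $w$ to the gallery. In (c), the concatenation of the two galleries crosses no hyperplane twice.
\end{proof}

\begin{prop}\label{basis}
For any choice of galleries, the elements
$$\rho_w=\rho(wa,b)\,w=c(wa,b)\,w+\sum_{u\prec w}f_{u,w}\,u,\qquad w\in\hW,$$
form a basis of the left $S$-module $\BB(a,b)$.
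\end{prop}

\begin{proof}
They are independent by triangularity. Let $D\in\BB(a,b)$, and let $w$ be maximal in the support of $D$. Put $g=\delta(wa,b)D_w$. Applying (H1) to $D$ and to $D^{a,b}$, we find that $g\in S$ and $\varepsilon(wa,b)g\in S$. The elements of $\Phi$ are primes of the factorial ring $S$. Two of them are associated only if they are equal, and then they have the same exponent in $\varepsilon(wa,b)$. Hence $\pi(wa,b)$ divides $g$, that is, $D_w\in S\,c(wa,b)$. Subtract a multiple of $\rho_w$ and use induction on the size of the order ideal generated by the support.
\end{proof}

From now on $k$ is a field which is a $\ZZ'$-algebra. Put $k[\ft]=S\otimes_{\ZZ'[m]}k$, where all $m_j$ act on $k$ by zero. We assume that
\begin{equation}\label{assume}
\text{no element of $\Delta\cup\Phi$ has zero image in $k[\ft]$.}
\end{equation}
Set $\BB_k(a,b)=\BB(a,b)\otimes_{\ZZ'[m]}k$. The denominators occurring in $\HH$ are products of roots, and by (\ref{assume}) the leading coefficients $c(wa,b)$ remain nonzero in $k(\ft)$. Therefore $\BB_k(a,b)$ embeds in $k(\ft)\rtimes\hW$, and the $\rho_w$ form a triangular basis of it over $k[\ft]$.

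\section{The varieties $M_\theta$ and the algebra $\Lambda$}

The subring $K[X]^W$ is central in $K\rtimes\hW$. For $\nu\in\ZZ^J$ put
$$A_\nu=K[X]^W\cap\BB(a-\nu,a).$$
This space does not depend on the regular point $a$, because $\varepsilon(a+\lambda-\nu,a)=\prod_\varphi\varphi^{\varphi(\lambda-\nu)}$ for $\lambda\in X$. Hence $A_\nu A_{\nu'}\subset A_{\nu+\nu'}$ and $A_\nu\BB(a,b)\subset\BB(a-\nu,b)$.

Fix a point $o\in E$ with $0<\alpha(o)<1$ for all $\alpha\in\Delta^+$ and $0<\varphi(o)<1$ for all $\varphi\in\Phi$. To obtain one, take all coordinates of the level small and positive, and the other component strictly dominant and much smaller.

\begin{lemma}\label{matrix}
We have $\BB(o-\nu,o)=\HH_0\otimes_{S^W}A_\nu\simeq\operatorname{Mat}_{|W|}(A_\nu)$.
\end{lemma}

\begin{proof}
Since $\varepsilon(uo,o)=1$ for $u\in W$, we have $\HH_0\subset\BB(o,o)$. So $\BB(o-\nu,o)$ is a bimodule over the matrix algebra $\HH_0$, and $S^W$ acts centrally. Such a bimodule is the tensor product of $\HH_0$ with the space of elements commuting with $\HH_0$. The centralizer of $\HH_0$ in $K\rtimes\hW$ is $K[X]^W$.
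\end{proof}

\begin{lemma}\label{monopole}
For every dominant $\mu\in X$ and every $\nu\in\ZZ^J$ there is an element of $A_\nu$ of the form
$$f_{\mu,\nu}=\sum_{u\in W/W_\mu}u(c_{\mu,\nu})\,y^{u\mu}+\sum_{\|\lambda\|<\|\mu\|}f_\lambda y^\lambda,\qquad c_{\mu,\nu}=c(o+\mu-\nu,o).$$
\end{lemma}

\begin{proof}
Choose $u\in W$ such that, for $\alpha\in\Delta^+$, we have $\alpha(uo)<0$ if $\alpha(\mu)>0$ and $\alpha(uo)>0$ if $\alpha(\mu)=0$. Put $w=y^\mu u$ and $z=w(o-\nu)$. The root hyperplanes separating $z$ from $o$ are the $\{\alpha=i\}$ with $\alpha\in\Delta^+$ and $0<i<\alpha(\mu)$. Hence
$$c(z,o)=\pm c_{\mu,\nu}\prod_{\alpha(\mu)>0}\alpha.$$

Consider a chain of reflections which exhibits a relation $w'\prec w$ for the pair $(o-\nu,o)$. The first hyperplane strictly separates $\mu=w(0)$ from $0$. Each later one weakly separates the current image of $0$ from $0$, because $0$ lies in the closure of the alcove of $o$. By Lemma \ref{norm}, $\|w'(0)\|<\|\mu\|$.

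Let $D=h_\mu\rho_w\in\BB(o-\nu,o)$, and let $\bar D\in K[X]$ be obtained from $D$ by replacing each $y^\lambda u'$ by $y^\lambda$. We have shown that $\bar D$ is the sum of $h_\mu c(z,o)y^\mu$ and of terms with $\|\lambda\|<\|\mu\|$. Since $u'\partial_0=\partial_0$ for $u'\in W$, we have
$$\partial_0D\mathbf e=f\mathbf e,\qquad f=\partial_0(\bar D)\in K[X]^W.$$
By Lemma \ref{matrix}, $f\in A_\nu$. As $c_{\mu,\nu}$ is $W_\mu$-invariant, the coefficient of $y^\mu$ in $f$ is $\pm c_{\mu,\nu}\partial_\mu(h_\mu)=\pm c_{\mu,\nu}$.
\end{proof}

Fix $\theta\in\ZZ^J$ and define
$$A=\bigoplus_{d\geq0}A_{d\theta}\otimes_{\ZZ'[m]}k,\qquad M_\theta=\Proj A.$$
By Lemma \ref{matrix} each component of $A$ embeds in $k(\ft)[X]$, so $A$ is a domain. The variety $M_0$ is the spectrum of the component of degree zero.

For $k=\CC$ these are the Coulomb branch of \cite{BFN1} and its partial resolutions from \cite{BFN3}, up to the sign convention for $\theta$. Indeed, $K[X]^W\cap\HH$ is the equivariant homology of the affine Grassmannian, and the two conditions defining $A_\nu$ are the description of the Coulomb branch in \cite{T}, applied to the group $G\times F$. The weights omitted from $\Phi$ only multiply the component of degree $d$ by the $d$-th power of a monomial in the $m_j$. This comparison is used only in section 8.

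There are finitely many chambers modulo $X\oplus\ZZ^J$, and the set of levels of each chamber is an open rational polyhedron in $\RR^J$. We call the hyperplanes spanned by the facets of these polyhedra {\it walls}. They form a locally finite $\ZZ^J$-stable arrangement in $\RR^J$. Fix $\kappa\in\RR^J$ lying on no wall. Choose a finite set $\Omega$ of regular points of level $\kappa$ which represents the $\hW$-orbits of all chambers meeting this level. Define
$$\Lambda=\bigoplus_{a,b\in\Omega}\BB_k(a,b).$$
This algebra does not depend on $\theta$, is defined over $\ZZ'$, and has the basis given by Proposition \ref{basis}.

For regular $a,b$ consider the graded $A$-module
$$R(a,b)=\bigoplus_{d\geq0}\BB_k(a-d\theta,b).$$
Let $\cA$ be the sheaf of algebras on $M_\theta$ associated with $\bigoplus_{a,b\in\Omega}R(a,b)$. Modules over $\Lambda$ and $\cA$ are right modules.

\section{Degeneration to toric modules}

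Let $L=X\oplus\ZZ\oplus\ZZ^\Phi$. Let $C\subset L\otimes\RR$ be the rational cone of all $(\lambda,d,(l_\varphi))$ with
\begin{equation}\label{cone}
\alpha(\lambda)\geq0\ \ (\alpha\in\Delta^+),\qquad d\geq0,\qquad l_\varphi\geq0,\qquad l_\varphi+\varphi(\lambda-d\theta)\geq0\ \ (\varphi\in\Phi).
\end{equation}
Put $l^0_\varphi(\mu,e)=(-\varphi(\mu-e\theta))_+$. By Gordan's lemma, the monoid $C\cap L$ is generated by the unit vectors of $\ZZ^\Phi$ and the points $(\mu,e,l^0(\mu,e))$, where $(\mu,e)$ runs over a finite set $\Sigma$.

Let $P$ be a graded polynomial ring over $k$ with two groups of variables. Those of the first group have degree zero and map to generators of the image of $S^W\otimes k$ in $A$. Those of the second group are denoted by $\tau_{\mu,e}$ for $(\mu,e)\in\Sigma$; they have degree $e$ and map to $f_{\mu,e\theta}$. Let $e_P$ be the sum of the degrees of the variables, and let $\omega_P=P(-e_P)$.

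We say that a graded $P$-module $R$ is {\it admissible} if it is finitely generated, $\Ext^i_P(R,\omega_P)=0$ for $i\neq\dim P-2n-1$, and the remaining $\Ext$ module is concentrated in positive degrees. In other words, $R$ is Cohen--Macaulay of pure dimension $2n+1$, and its canonical module lives in positive degrees. By duality for finite morphisms, this can be checked over any commutative graded algebra which is finite over $P$ and through which $P$ acts.

\begin{prop}\label{CM}
If the regular points $a$ and $b$ have the same level, then $R(a,b)$ is admissible.
\end{prop}

\begin{proof}
Move $a$ and $b$ within their chambers, keeping their levels equal, so that both are rational and $\alpha(ua-b)\notin\ZZ$ for all $u\in W$ and $\alpha\in\Delta$. Then, for each $w\in\hW$, the vector $wa-b$ lies in an open Weyl chamber.

Filter $R=R(a,b)$ by the maximum of $\|wa-b\|$ over the support. The jumps of this filtration form a discrete set which is bounded below. By Lemma \ref{norm} and Proposition \ref{basis}, $\operatorname{gr}R$ is the free $k[\ft]$-module on the leading terms $c(wa-d\theta,b)w$, for $w\in\hW$ and $d\geq0$. Give the variable $\tau_{\mu,e}$ the filtration degree $\|\mu\|$, and the other variables the filtration degree zero. Then $R$ is a filtered $P$-module. Suppose that $wa-b$ lies in the image of the dominant Weyl chamber under $v\in W$. By Lemma \ref{monopole} and the equality case of the triangle inequality, $\tau_{\mu,e}$ acts on the corresponding leading term as multiplication by $v(c_{\mu,e\theta})y^{v\mu}$.

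Thus $\operatorname{gr}R$ is a direct sum of $P$-modules indexed by pairs $(u,v)\in W\times W$. The summand for $(u,v)$ collects the terms $w=y^\lambda u$ for which $wa-b$ lies in the Weyl chamber given by $v$. We show that each summand $Y$ is admissible. Applying $v^{-1}$ and renaming $v^{-1}ua$ and $v^{-1}b$ as $a$ and $b$, we may assume that $u=v=1$. Then $Y$ has the $k[\ft]$-basis
$$[\lambda,d]=c(a+\lambda-d\theta,b)\,y^\lambda,\qquad \lambda+a-b\ \text{ dominant},\quad d\geq0.$$
On this set the exponents of the roots in $c(a+\lambda-d\theta,b)$ are affine functions of $\lambda$, so the denominators multiply exactly. Hence
\begin{equation}\label{action}
\tau_{\mu,e}\,[\lambda,d]=\prod_{\varphi\in\Phi}\bar\varphi^{\;l_\varphi(\lambda,d)+l^0_\varphi(\mu,e)-l_\varphi(\lambda+\mu,d+e)}\,[\lambda+\mu,d+e],
\end{equation}
where
$$l_\varphi(\lambda,d)=\bigl(\fl{\varphi(b)}-\fl{\varphi(a)}-\varphi(\lambda-d\theta)\bigr)_+.$$

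Since $a$ and $b$ have the same level, $a-b\in X\otimes\mathbb Q$. Consider the rational vector
$$\xi=\Bigl(a-b,\ 0,\ \bigl(\varphi(b)-\fl{\varphi(b)}\bigr)_{\varphi\in\Phi}\Bigr)\in L\otimes\mathbb Q.$$
Let $p=(\lambda,d,(l_\varphi))\in L$. The third inequality in (\ref{cone}) holds for $p+\xi$ if and only if $l_\varphi\geq0$. The fourth one reads
$$l_\varphi+\varphi(\lambda-d\theta)+\varphi(a)\geq\fl{\varphi(b)},$$
and here $\varphi(a)$ may be replaced by $\fl{\varphi(a)}$. Consequently
\begin{equation}\label{shift}
p+\xi\in C\iff \lambda+a-b\text{ is dominant},\ \ d\geq0,\ \ l_\varphi\geq l_\varphi(\lambda,d)\text{ for all }\varphi.
\end{equation}

Let $\widetilde Y$ be the $k[C\cap L]$-module spanned by $C\cap(L+\xi)$, graded by $d$. Put $L'=L+\ZZ\xi$. The normal semigroup ring $k[C\cap L']$ is finite over $k[C\cap L]$, and $\widetilde Y$ is a direct summand of it. By the theorems of Hochster and of Danilov and Stanley \cite[Theorem 6.3.5]{BH}, over any field this ring is Cohen--Macaulay, and its canonical module is spanned by the points of $L'$ in the interior of $C$. (A linear subspace contained in $C$ only contributes Laurent variables of degree zero.) Interior points have $d>0$. So $\widetilde Y$ is Cohen--Macaulay of dimension $n+1+|\Phi|$, and its canonical module lives in positive degrees.

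Let $z_\varphi\in k[C\cap L]$ correspond to the unit vectors of $\ZZ^\Phi$. By (\ref{shift}), $\widetilde Y$ is free over the polynomial ring $k[z_\varphi]_{\varphi\in\Phi}$, with a basis indexed by the same pairs $(\lambda,d)$ as the basis of $Y$. By (\ref{action}),
$$Y\simeq(k[\ft]\otimes\widetilde Y)/(z_\varphi-\bar\varphi)_{\varphi\in\Phi}.$$
By freeness, the elements $z_\varphi-\bar\varphi$ form a regular sequence, and they have degree zero. The ring
\begin{equation}\label{ringU}
U=(k[\ft]\otimes k[C\cap L])/(z_\varphi-\bar\varphi)_{\varphi\in\Phi}
\end{equation}
is finite over $P$. Therefore $Y$ is admissible, and so is $\operatorname{gr}R$.

Since the filtration is discrete and bounded below, a homogeneous resolution of $\operatorname{gr}R$ by finitely generated free modules lifts to a filtered free resolution of $R$, compatible with the grading by $d$. So $R$ is finitely generated. Dualizing this resolution shows that $\operatorname{gr}\Ext^i_P(R,\omega_P)$ is a subquotient of $\Ext^i_P(\operatorname{gr}R,\omega_P)$ in each degree $d$. Hence $R$ is admissible.
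\end{proof}

\begin{corollary}\label{vanishing}
The scheme $M_\theta$ is an integral Cohen--Macaulay variety of dimension $2n$, projective over $M_0$. The sheaf $\cA$ is coherent and maximal Cohen--Macaulay, and
$$H^0(M_\theta,\cA)=\Lambda,\qquad H^i(M_\theta,\cA)=0\ \text{ for }i>0.$$
\end{corollary}

\begin{proof}
By Lemma \ref{matrix}, $R(o,o)\simeq\operatorname{Mat}_{|W|}(A)$. So the domain $A$ is finite over $P$ and Cohen--Macaulay of dimension $2n+1$, and each $R=R(a,b)$ with $a,b\in\Omega$ is a maximal Cohen--Macaulay $A$-module. This gives the assertions about $M_\theta$ and the local properties of $\cA$.

For the cohomology it suffices to show that $H^i_{A_+}(R)=H^i_{P_+}(R)$ vanishes in degree zero for all $i$. The canonical module of $R$ has a free resolution with generators in positive degrees. By biduality, $R$ is quasi-isomorphic to a complex of finite sums of modules $P(j-e_P)$ with $j\geq1$. The local cohomology $H^\cdot_{P_+}(P)$ lives in degrees $\leq-e_P$, so that of $P(j-e_P)$ lives in negative degrees.
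\end{proof}

Replacing $\theta$ by a positive multiple changes neither $M_\theta$ nor $\cA$. From now on we assume that $A$ is generated in degree one over its component of degree zero. Then $\cO(1)$ is invertible and embeds $M_\theta$ in a projective space over $M_0$.

\section{The sheaf $\cA$ in codimension one}

For $a,b\in\Omega$ let $I(a,b)\subset R(a,b)$ be spanned by the compositions
$$a-d\theta\longrightarrow o-e\theta\longrightarrow b,\qquad e\in\ZZ.$$
This is a submodule over $A$, and over $k[\ft]$ acting on the left.

\begin{lemma}\label{small}
The $A$-module $R(a,b)/I(a,b)$ has Krull dimension at most $2n-1$.
\end{lemma}

\begin{proof}
The quotient is annihilated by $g=\pi(o,b)\pi(b,o)$, which is nonzero in $k[\ft]$ by (\ref{assume}).

Let $w=y^\lambda u$ and $z=wa-d\theta$. There is a point $p=o+\lambda'-e\theta$, with $\lambda'\in X$ and $e\in\ZZ$, whose distance from the midpoint of $[z,b]$ is bounded independently of $w$ and $d$. Hence there is a constant $c_0$ with the following property: if $|\gamma(\lambda-d\theta)|>c_0$ for all $\gamma\in\Delta\cup\Phi$, then each $\gamma(p)$ lies between $\gamma(z)$ and $\gamma(b)$. In this case Lemma \ref{gallery}(c) allows us to choose the basis element $\rho_w$ so that it factors through $p$. As $p\simeq o-e\theta$, this basis element lies in $I(a,b)$.

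Now pass to the associated graded modules, as in the proof of Proposition \ref{CM}. This preserves dimension. We find that $\operatorname{gr}(R/I)$ is a quotient of a finite sum of modules $\bar Y$ of the following kind. Each $\bar Y$ is a finitely generated $(X\oplus\ZZ)$-graded module over the ring $U$ from (\ref{ringU}). It is annihilated by a nonzero element of $k[\ft]$, and its degrees lie within a bounded distance of a finite union of hyperplanes in $(X\oplus\ZZ)\otimes\RR$.

Let $\mathfrak p$ be an associated prime of $\bar Y$. It is homogeneous, and a shift of $U/\mathfrak p$ embeds in $\bar Y$. So the monoid of degrees of the domain $U/\mathfrak p$ has rank at most $n$. Each homogeneous component of $U/\mathfrak p$ is a cyclic module over $k[\ft]/(\mathfrak p\cap k[\ft])$, and this ring has dimension at most $n-1$. Therefore $U/\mathfrak p$ has transcendence degree at most $2n-1$.
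\end{proof}

\begin{prop}\label{bundle}
There is a coherent sheaf $\cQ^0$ on $M_\theta$ with a left action of $\cA$ such that, outside a closed subset of codimension at least two, $\cQ^0$ is locally free and $\cA=\cEnd(\cQ^0)$. On the smooth locus of $M_\theta$ the double dual $\cQ$ of $\cQ^0$ is locally free, and $\cA=\cEnd(\cQ)$.
\end{prop}

\begin{proof}
Let $\cQ^0$ and $\cQ'$ be the sheaves associated with $\bigoplus_{b\in\Omega}R(o,b)\mathbf e$ and $\bigoplus_{a\in\Omega}\mathbf eR(a,o)$. Left multiplication by $\pi(b,o)$ embeds $R(o,b)$ in $R(o,o)$, so $\cQ^0$ is coherent. By Lemma \ref{matrix}, composition gives pairings
$$\cQ'\otimes\cQ^0\to\cO,\qquad\cQ^0\otimes\cQ'\to\cA.$$
Since $\HH_0\mathbf e\HH_0=\HH_0$, Lemma \ref{small} shows that the second pairing is surjective outside a closed subset of codimension at least two. There we can write locally $1=\sum_iq_iq'_i$ with $q_i\in\cQ^0$ and $q_i'\in\cQ'$. By the dual basis lemma, $\cQ^0$ is locally free. Moreover, $\psi\mapsto\sum_i\psi(q_i)q'_i$ is inverse to the map $\cA\to\cEnd(\cQ^0)$.

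On the smooth locus the maximal Cohen--Macaulay sheaf $\cA$ is locally free. It agrees in codimension one with the reflexive sheaf $\cEnd(\cQ)$, so the two are equal. By a theorem of Auslander and Goldman \cite[Theorem 4.4]{AG}, a finitely generated reflexive module over a regular local ring is free if its endomorphism ring is free. Hence $\cQ$ is locally free.
\end{proof}

\section{Representification of Coulomb branches}

It remains to show that $\cA$ generates the derived category of $\cA$-modules. This is clear for $\theta=0$, since $M_0$ is affine. So assume that $\theta\neq0$. Let $E'\subset E$ be the affine subspace of points whose level has the form $\kappa+s\theta$. We call $s$ the {\it height} of such a point. For a regular $b\in E'$ let $\cP_b$ be the $\cA$-module associated with $\bigoplus_{a\in\Omega}R(a,b)$. It depends functorially on $b$, and
\begin{equation}\label{twist}
\bigoplus_{b\in\Omega}\cP_{b+d\theta}=\cA(d).
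\end{equation}

Fix a point $\sigma\in E'$ of height $s_0$, and let $W_\sigma$ be its stabilizer in $\hW$. This is a finite group. Let $V\subset E'$ be a $W_\sigma$-stable ball around $\sigma$ which meets only hyperplanes passing through $\sigma$. For regular $x,b\in V$ let $\BB_\sigma(x,b)\subset\BB_k(x,b)$ consist of the elements supported on $W_\sigma$. These spaces form a subcategory $\BB_\sigma$ of $\BB_k$. A hyperplane separating two points of $V$ passes through $\sigma$, so $\rho_w\in\BB_\sigma(x,b)$ for $w\in W_\sigma$. By triangularity, these elements form a $k[\ft]$-basis of $\BB_\sigma(x,b)$.

\begin{lemma}\label{local}
Let $a\in E'$ be a regular point of height less than $s_0$. The restriction of the functor $\BB_k(a,\cdot)$ to $\BB_\sigma$ is a direct sum of functors $\BB_\sigma(x,\cdot)$, where the $x\in V$ are regular points of height less than $s_0$.
\end{lemma}

\begin{proof}
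Let $g$ run over a set of representatives of $W_\sigma\backslash\hW$. Choose $x_g\in V$ on the open segment from $\sigma$ to $ga$. This point has height less than $s_0$. It is regular, because a hyperplane through $\sigma$ and $x_g$ would contain $ga$. Precomposition with the morphisms $\rho(ga,x_g)g\in\BB_k(a,x_g)$ defines a map
\begin{equation}\label{decomp}
\bigoplus_g\BB_\sigma(x_g,b)\to\BB_k(a,b),
\end{equation}
which is natural in $b\in\BB_\sigma$. By Lemma \ref{gallery}(b), it sends the basis element $\rho(wx_g,b)w$, for $w\in W_\sigma$, to
$$\rho(wx_g,b)\,\rho(wga,wx_g)\,wg.$$
No hyperplane through $\sigma$ separates $wga$ from $wx_g$, while every hyperplane separating $wx_g$ from $b$ passes through $\sigma$. By Lemma \ref{gallery}(c), this element is a choice of $\rho_{wg}$. By Proposition \ref{basis}, the map (\ref{decomp}) sends a basis to a basis.
\end{proof}

\begin{lemma}\label{resolution}
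For each regular $b\in V$ there is an exact sequence of $\cA$-modules
$$\dots\to\mathcal C_1\to\mathcal C_0\to\cP_b\to0,$$
in which each $\mathcal C_i$ is a finite sum of modules $\cP_x$, with $x\in V$ of height less than $s_0$.
\end{lemma}

\begin{proof}
Finitely many chambers meet the part of $V$ below height $s_0$. Choose a point of this part in each of them, and let $\mathbf x$ be the formal direct sum of these points. The ring $\BB_\sigma(\mathbf x,\mathbf x)$ and its module $\BB_\sigma(\mathbf x,b)$ are finite over the Noetherian ring $S^W\otimes k$, which acts centrally. Choose a resolution of this module by finitely generated free modules. It is given by a complex
\begin{equation}\label{complex}
\dots\to\mathbf x^{\oplus n_1}\to\mathbf x^{\oplus n_0}\to b\to0
\end{equation}
in the additive envelope of $\BB_\sigma$, which becomes exact under $\BB_\sigma(\mathbf x,\cdot)$. By Lemma \ref{local}, the complex (\ref{complex}) also becomes exact under $\BB_k(a-d\theta,\cdot)$ for all $a\in\Omega$ and $d>-s_0$. So the associated complex of sheaves is exact.
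\end{proof}

Recall that a vector bundle is {\it tilting} if it has no higher self-extensions and generates the unbounded derived category of quasi-coherent sheaves.

\begin{theo}\label{main}
Let $G$ be a connected reductive group and $N$ a finite-dimensional representation of $G$. Let $k$ be a field in which the torsion index of $G$ is invertible and which satisfies (\ref{assume}). Let $\theta\in\ZZ^J$ be arbitrary, and let $\kappa$ lie on no wall.

(a) The variety $M_\theta$ is Cohen--Macaulay, the sheaf of algebras $\cA$ is maximal Cohen--Macaulay, and $R\Gamma(M_\theta,\cA)=\Lambda$.

(b) The functor $R\Gamma$ is an equivalence $D^b(\coh(M_\theta,\cA))\to D^b(\rmod\Lambda)$.

(c) If $M_\theta$ is smooth, then $\cQ$ is a tilting bundle with $\End(\cQ)=\Lambda$, and $\RHom(\cQ,\cdot)$ is an equivalence $D^b(\coh M_\theta)\to D^b(\rmod\Lambda)$.
\end{theo}

\begin{proof}
Statement (a) is Corollary \ref{vanishing}.

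In (b) we may assume that $\theta\neq0$. Let $\cE$ be a complex of quasi-coherent $\cA$-modules with $R\Gamma(\cE)=0$. Say that a real number $s$ is good if $\RHom_\cA(\cP_b,\cE)=0$ for all regular $b\in E'$ of height $s$. By the choice of $\Omega$, the number $0$ is good. Call $s$ critical if $\kappa+s\theta$ lies on a wall. The critical numbers form a discrete set which contains no integers. On an interval without critical numbers, the set of chambers meeting height $s$ is constant. So either all numbers in such an interval are good, or none is.

Let $s_0$ be critical, and suppose that the numbers just below $s_0$ are good. Consider a chamber which meets the heights just above $s_0$. The closure of its intersection with $E'$ is a polyhedron, so it contains a point $\sigma$ of height $s_0$. Choose a small ball $V$ around $\sigma$, and a point $b\in V$ in our chamber. Lemma \ref{resolution} gives $\RHom_\cA(\cP_b,\cE)=0$. Thus the numbers just above $s_0$ are good. By induction, all integers $d\geq0$ are good.

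By (\ref{twist}), $R\Gamma(\cE(-d))=0$ for all $d\geq0$. Embed $M_\theta$ in $\mathbb P^l\times M_0$ by means of $\cO(1)$. By Beilinson's resolution of the diagonal, the direct image of any complex $\cE$ is a finite iterated extension of the complexes
\begin{equation}\label{beil}
\Omega^d_{\mathbb P^l}(d)[d]\otimes R\Gamma(\cE(-d)),\qquad 0\leq d\leq l.
\end{equation}
In our case this gives $\cE=0$. So $\cA$ is a compact generator. By (a) and \cite{Ke}, the functor $R\Gamma$ is an equivalence of unbounded derived categories, with inverse $(\cdot)\otimes^L_\Lambda\cA$.

The functor $R\Gamma$ preserves boundedness and coherence, since $M_\theta$ is projective over $M_0$. The inverse functor takes a bounded complex of finitely generated modules to a complex $\cE$ with coherent cohomology. Each $\cA(d)$ is compact, hence lies in the thick subcategory generated by $\cA$. Therefore each $R\Gamma(\cE(-d))$ is bounded, and (\ref{beil}) shows that $\cE$ is bounded. This proves (b).

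If $M_\theta$ is smooth, then by Proposition \ref{bundle} the functor $\mathcal Hom(\cQ,\cdot)$ identifies $\cO$-modules with $\cA$-modules. So (c) follows from (a) and the proof of (b).
\end{proof}

\begin{corollary}\label{flop}
(a) For fixed $G$, $N$ and $k$, all smooth varieties $M_\theta$ are derived equivalent.

(b) If some $M_\theta$ is smooth, then $\Lambda$ is a noncommutative crepant resolution of $M_0$. That is, $\Lambda$ has finite global dimension, is maximal Cohen--Macaulay over $k[M_0]$, and is the endomorphism ring of a reflexive $k[M_0]$-module.
\end{corollary}

\begin{proof}
Statement (a) holds because $\Lambda$ does not depend on $\theta$. In (b), the global dimension is finite because $\Lambda$ is the endomorphism ring of a tilting bundle on a smooth variety which is projective over an affine one \cite[Theorem 7.6]{HV}. The proof of Corollary \ref{vanishing}, applied to $R(o,o)$, gives $k[M_0]=H^0(M_\theta,\cO)$, so $M_0$ is normal. Now apply Corollary \ref{vanishing} and Proposition \ref{bundle} with $\theta=0$.
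\end{proof}

\section{Representification of instanton moduli spaces}

We now apply Theorem \ref{main} to two classical families of schemes over $\ZZ$. In both cases $G$ is a product of general linear groups and $N$ comes from a quiver, so every field $k$ is allowed. Write $x_{i,h}$ for the coordinates on $\ft$, where $i$ labels the factors of $G$. Write $y_{i,h}$ for the corresponding coordinates on $T^\vee=\Spec\ZZ[X]$. Let $\ft^\circ$ be the $\ZZ$-scheme on which all $x_{i,h}$ and all their differences are invertible. For each family we describe a smooth $\ZZ$-scheme $\fM$ of relative dimension $2n$ and a quasi-finite morphism
$$j:\ft^\circ\times T^\vee\to\fM.$$

{\it Instantons.} Place $\ell\geq1$ arrows and $r\geq1$ marks on a circle, in any order. The arrows cut the circle into $\ell$ arcs. To the arc $p\in\ZZ/\ell$ attach a space $V_p$ of dimension $v$. To the arrows attach maps $C_p:V_p\to V_{p+1}$ and $D_p:V_{p+1}\to V_p$. To a mark $i$ on the arc $p$ attach a vector $\mathsf a_i\in V_p$ and a covector $\mathsf b_i\in V_p^*$. We require that
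$$D_pC_p-C_{p-1}D_{p-1}=\sum_{i\text{ on }p}\mathsf a_i\mathsf b_i,$$
and that the $\mathsf a_i$ generate $\bigoplus_pV_p$ under the maps $C_p,D_p$. Let $\fM$ be the quotient by $\prod_pGL(V_p)$. This is the Nakajima variety of the cyclic quiver with dimension vector $(v,\dots,v)$ and arbitrary framing. For $\ell=1$ it is $\fM(r,v)$. In general, its complex points are framed $\ZZ/\ell$-equivariant torsion free sheaves of rank $r$ on the plane.

By the generation condition the group acts freely and the equations are submersive. So $\fM$ is smooth over $\ZZ$, of relative dimension $2rv$. It is projective over an affine scheme of finite type, and every product of positive powers of the $\det V_p$ is ample.

Let $\ell_i$ be the number of arrows between the marks $i$ and $i+1$, for $i\in\ZZ/r$. We take
$$G=GL(v)^r,\qquad N=\bigoplus_{i\in\ZZ/r}\operatorname{Hom}(\CC^v_i,\CC^v_{i+1})\oplus\bigoplus_{i\in\ZZ/r}(\CC^v_i)^{\oplus\ell_i}.$$
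To define $j$, use the standard space of dimension $v$ between the marks $i$ and $i+1$. On the arrows there put $C=1$ and $D=\operatorname{diag}(x_{i,1},\dots,x_{i,v})$, and put $\mathsf a_i=(1,\dots,1)^t$. If $r\geq2$, put $\mathsf b_{i+1}=(y_{i,1},\dots,y_{i,v})$, and identify the spaces on the two sides of the mark $i+1$ by the invertible Cauchy matrix
$$\bigl(y_{i,h'}/(x_{i+1,h}-x_{i,h'})\bigr)_{h,h'}.$$
If $r=1$, put $\mathsf b_1=0$ and identify the two spaces by $\operatorname{diag}(y_{1,1},\dots,y_{1,v})$. The equations and the generation condition hold. The pair $(x,y)$ is determined by its image up to the action of $W$, so $j$ is quasi-finite.

{\it The Springer resolution.} Let $\fM$ be the cotangent bundle of the variety of complete flags in dimension $v$. We take $G=GL(1)\times\dots\times GL(v-1)$ and $N=\bigoplus_{i<v}\operatorname{Hom}(\CC^i,\CC^{i+1})$, with the last summand split into $v$ parts. Put $x_{v,h}=0$. There is a unique $v\times v$ matrix $Z$ with the following two properties. First, its upper left $i\times i$ corner $Z_i$ has characteristic polynomial $\chi_i(s)=\prod_h(s-x_{i,h})$. Second, for $i<v$ the minor of $x_{i,h}-Z$ with rows $1,\dots,i$ and columns $1,\dots,i-1,i+1$ equals $y_{i,h}$.

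Indeed, suppose that $Z_i$ has been constructed. Since $\chi_{i-1}(x_{i,h})$ is invertible, $Z_i$ has a basis of eigenvectors with last coordinate $1$. In this basis the entries of the next column are $\pm y_{i,h}/\chi_i'(x_{i,h})$. They are invertible, so $\chi_{i+1}$ determines the next row and the next diagonal entry. The matrix $Z$ is regular nilpotent. Hence it lifts uniquely to $\fM$, and this defines $j$.

In both cases we use the following known result over $\CC$.

\begin{itemize}
\item[(C)] There are an element $\theta$, an ample line bundle $\mathcal L$ on $\fM$, and an isomorphism of graded algebras from $\bigoplus_dH^0(\fM_\CC,\mathcal L^d)$ to the algebra $A$ for $k=\CC$. It is given by $j^*$ and a trivialization of $j^*\mathcal L$, up to a $W$-equivariant rescaling of the $y_{i,h}$ by invertible functions on $\ft^\circ_\CC$.
\end{itemize}
For instantons this is the identification of Coulomb branches with bow varieties in \cite[Section 6]{NT}, extended to the resolutions and their determinant line bundles in \cite{BFN3}. For the Springer resolution it is the identification with slices in the affine Grassmannian in \cite[Section 3]{BFN2}, extended to the resolutions in \cite{BFN3}. The slice in question is the nilpotent cone.

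\begin{prop}\label{models}
In both cases $\fM_k\simeq M_\theta$ for every field $k$.
\end{prop}

\begin{proof}
First, the fibers of $\fM$ over $\Spec\ZZ$ are integral. This is clear for the Springer resolution. For instantons, scaling all the data grades the ring $H^0(\fM,\cO)$ by nonnegative integers. Its component of degree zero is $\ZZ$, since $\fM_\CC$ is connected by (C). So the reductions of this ring modulo primes have connected spectra. By Zariski's connectedness theorem the fibers of $\fM$ are connected, and they are smooth.

Put $\cO^\circ=\ZZ[\ft^\circ\times T^\vee]$. Every unit of $\cO^\circ\otimes\CC$ is a constant times a unit of $\cO^\circ$. By $W$-equivariance, the constant in the rescaling of $y_{i,h}$ in (C) depends, up to sign, only on $i$. The algebra $A$ is graded by $d$ and, for each $i$, by the total degree in the variables $y_{i,h}$. Composing (C) with an automorphism defined by these gradings, we may assume that the rescaling and the trivialization are defined over $\ZZ$. Then for each $d$ the two groups
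$$A_{d\theta}\otimes_{\ZZ[m]}\ZZ\qquad\text{and}\qquad H^0(\fM,\mathcal L^d)$$
embed in $\cO^\circ$ and have the same complex span.

Both subgroups are saturated in $\cO^\circ$. For the first this holds because its reduction modulo any prime $p$ embeds in $\mathbb F_p(\ft)[X]$, see section 4. For the second, note that $j$ is quasi-finite, so it is dominant on each fiber over $\Spec\ZZ$. As these fibers are integral, a section whose pullback is divisible by $p$ is itself divisible by $p$. Hence the two subgroups are equal. Now take $\Proj$ and extend scalars to $k$.
\end{proof}

\begin{corollary}\label{inst}
Let $k$ be any field. Let $\fM$ be $\fM(r,v)$, or more generally one of the cyclic quiver varieties above, or the cotangent bundle of the flag variety of $GL(v)$. Then $\fM_k$ carries a tilting bundle with endomorphism algebra $\Lambda$, and
$$D^b(\coh\fM_k)\simeq D^b(\rmod\Lambda).$$
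The affine variety $\Spec H^0(\fM_k,\cO)$ is Cohen--Macaulay, and $\Lambda$ is a noncommutative crepant resolution of it.
\end{corollary}

\begin{proof}
By Proposition \ref{models}, the variety $M_\theta$ is smooth over $k$. Apply Theorem \ref{main} and Corollary \ref{flop}.
\end{proof}

\end{document}
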